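\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
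\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\title[Doubly periodic viscous waves without surface tension]{Doubly periodic viscous surface waves without surface tension: existence, uniqueness and generic nonexistence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the three-dimensional free boundary Navier--Stokes equations in a doubly periodic layer, with gravity and without surface tension. Our setting includes traveling waves driven by a bulk force and a surface stress, and steady flow down an incline with an uneven bed. We prove that for every small smooth datum there is a smooth solution for all velocities outside a set of small measure. The streamlines on its free surface are quasi-periodic. Small traveling waves are unique for every nonzero velocity. On the other hand, the forces that generate a small smooth solution form a nowhere dense set. For generic data, the set of velocities at which such a solution exists is therefore nowhere dense and of nearly full measure.
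\end{abstract}

\maketitle

\section{Introduction}

This paper concerns steady flows of a viscous incompressible fluid in a three-dimensional layer that is periodic in both horizontal directions and whose upper surface is free of surface tension. Let $\T^2=\R^2/\Gamma$, where $\Gamma$ is any lattice. The fluid domain and its free surface are
\[
\Omega=\{(x,y)\in\T^2\times\R : -1+\beta(x)<y<\eta(x)\},\qquad \Sigma=\{y=\eta(x)\}.
\]
The bed profile $\beta$ is given. The function $\eta$ is unknown, and we fix the volume by requiring that it have mean zero. We choose units in which the reference depth, the density and the viscosity equal one, and we write $N=(-\nabla\eta,1)$ and $\DD u=\nabla u+(\nabla u)^T$. Vectors in $\R^2$ are identified with horizontal vectors in $\R^3$. The velocity $u=(u',u_3)$ and the pressure $p$ satisfy
\begin{equation}\label{main}
\begin{cases}
u\cdot\nabla u-\Delta u+\nabla p=2\theta v-ge_3+f &\text{in }\Omega,\\
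\di u=0&\text{in }\Omega,\\
u=(1-\theta)v&\text{on }\{y=-1+\beta(x)\},\\
(\DD u-pI-T)N=0&\text{on }\Sigma,\\
u\cdot N=0&\text{on }\Sigma.
\end{cases}
\end{equation}
Here $g>0$ and $\theta\in\{0,1\}$ are fixed, and $v\in\R^2$ is a parameter. The bulk force $f$ and the symmetric stress tensor $T$ are given on $\T^2\times[-2,1]$. We call $\fd=(f,T,\beta)$ the data. When $\fd=0$ there is the flat solution
\begin{equation}\label{flat}
\eta=0,\qquad u=U_v(y):=(1-\theta y^2)v,\qquad p=-gy,
\end{equation}
whose velocity at the surface is $v$.

The two values of $\theta$ correspond to two physical problems. For $\theta=0$ and $\beta=0$, the system describes a wave generated by a force and a stress that travel over a horizontal bed with velocity $-v$, seen in the moving frame. For $\theta=1$ it describes steady flow down an incline. In that case $2v$ is the component of gravity along the incline, \eqref{flat} is the Nusselt flow, and $\abs v$ is its Reynolds number.

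Traveling waves for the free boundary Navier--Stokes equations were constructed by Leoni and Tice \cite{LT} in an infinite layer, and by Koganemaru and Tice \cite{KT} in periodic and slightly inclined layers. For every nonzero speed, these papers produce a solution for all sufficiently small data. Both assume that either the surface tension is positive or the fluid is two-dimensional. Surface tension is also assumed for the stationary and slow waves of \cite{ST} and for the large periodic waves of \cite{BN}. The roll waves of \cite{AW} allow zero surface tension but are two-dimensional, as are the flows over a perturbed incline in \cite{ABo}. In three dimensions without surface tension, the closest work is that of Abergel and Bailly \cite{AB}, who obtained steady channel flows in weighted Sobolev spaces by a Nash--Moser argument. Such an argument had been used for a bounded body of fluid by Bemelmans \cite{Bem}. As far as we know, the doubly periodic problem \eqref{main} has remained open, even for small data. We show that its answer differs from that in \cite{LT,KT}, and that the difference comes from the dynamics of the horizontal surface velocity
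\begin{equation}\label{defV}
V(x)=u'(x,\eta(x)),
\end{equation}
regarded as a vector field on $\T^2$.

For an integer $s\ge0$ let $\norm{\cdot}_s$ denote the $W^{s,\infty}$ norm. Given an integer $n$, we define the \emph{size} of $(\eta,u,p)$ to be
\[
\norm{\eta}_n+\norm{u-U_v}_{H^5(\Omega)}+\norm{p+gy}_{H^4(\Omega)}.
\]
Our results hold for $v$ in the set $\cR$ of \emph{regular velocities} of Definition \ref{def:regular}. If $\theta=0$, then $\cR=\R^2\setminus\{0\}$. If $\theta=1$, then $\cR$ is an open set of full measure that contains all small $v\neq0$. The first result gives uniqueness for all regular velocities and existence for most of them.

\begin{thm}[Proved in Section \ref{sec:nonlinear}]\label{thm:exist}
There are absolute constants $n,n'\in\mathbb N$, $n\le n'$, and $\kappa>0$ with the following property. For every compact set $\cC\subset\cR$ there exist $\delta>\ep_0>0$ and $C>0$ such that the statements below hold for all smooth data.
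\begin{enumerate}
\item If $v\in\cC$ and $\norm{\fd}_n<\delta$, then \eqref{main} has at most one solution of size less than $\delta$. Two such solutions with the same $v$ and with data $\fd_1,\fd_2$ satisfy $\norm{\eta_1-\eta_2}_{H^{-1}}\le C\norm{\fd_1-\fd_2}_n$.
\item If $\ep:=\norm{\fd}_{n'}\in(0,\ep_0)$, then there is a compact set $\cG\subseteq\cC$ with
\[
\abs{\cC\setminus\cG}\le C\ep^\kappa
\]
such that for every $v\in\cG$ the system \eqref{main} has a smooth solution of size at most $C\ep^{1/2}<\delta$. Its surface velocity $V$ is smoothly conjugate to a constant Diophantine vector field.
\end{enumerate}
\end{thm}

From now on a solution is called \emph{small} if its size is less than $\delta$. Let $\cD$ be the set of smooth data with $\norm{\fd}_n<\delta$, endowed with the $C^\infty$ topology. The second result shows that an exceptional set of velocities cannot be avoided.

\begin{thm}[Proved in Section \ref{sec:non}]\label{thm:non}
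There is a relatively open set $\cN\subset\cC\times\cD$ with the following properties.
\begin{enumerate}
\item If $(v,\fd)\in\cN$, then \eqref{main} has no small solution.
\item If \eqref{main} has a small smooth solution for $(v,f,T,\beta)\in\cC\times\cD$, then there are forces $f_j\to f$ in $C^\infty$ such that $(v,f_j,T,\beta)\in\cN$.
\end{enumerate}
In particular, for each fixed $(v,T,\beta)$ the forces that admit a small smooth solution form a nowhere dense set.
\end{thm}

\begin{cor}[Proved in Section \ref{sec:non}]\label{cor}
For a residual set of smooth data with $\norm{\fd}_{n'}<\ep_0$, the set of $v\in\cC$ for which \eqref{main} has a small smooth solution is nowhere dense in $\cC$, although it contains a compact set of measure at least $\abs{\cC}-C\norm{\fd}_{n'}^\kappa$.
\end{cor}

We add a few comments on these statements.
\begin{enumerate}
\item Theorem \ref{thm:non} applies to the flat solution. Thus for $\theta=0$ and every $v\ne0$ there are forces, arbitrarily small in $C^\infty$, that generate no small traveling wave. At high regularity, the theorem of \cite{KT} therefore does not extend to three dimensions with zero surface tension.
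\item With $\theta=1$, $f=0$ and $T=0$, Theorem \ref{thm:exist} gives steady flows driven by gravity alone over any sufficiently small smooth doubly periodic bed. No symmetry is required, and the Reynolds number need not be small.
\item Uniqueness and nonexistence are asserted among small solutions only. Also, Theorem \ref{thm:non} perturbs the bulk force. We do not prove generic nonexistence within the narrower classes of pure surface pressures or pure bed profiles.
\end{enumerate}

We now describe the proofs. For given $\eta$ we solve the first four equations of \eqref{main}. The last one then becomes a scalar equation $\Phi(\eta,v,\fd)=0$ on $\T^2$, whose linearization is, up to sign,
\begin{equation}\label{introL}
L\zeta=\di(V\zeta)+K\zeta .
\end{equation}
We show that $K$ is the sum of a Fourier multiplier with symbol $g/(2\abs\xi)+O(\abs\xi^{-2})$ and a small remainder of order $-1$. For $\theta=0$ the multiplier is essentially the normal-stress to normal-Dirichlet map of \cite{LT}, which is studied on curved domains in \cite{BN}. The analogous splitting of the Dirichlet--Neumann operator is used for Darcy flow in \cite{NT}. With surface tension $K$ would have order one, and for a two-dimensional fluid the transport term would be elliptic. In our case the only control on the frequencies orthogonal to $V$ is a damping of order $-1$, while the perturbation $\di((V-v)\zeta)$ has order one.

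Uniqueness comes from a cancellation that is special to two-dimensional surfaces. A covector normal to a streamline is stretched by the flow at exactly the rate $-\di V$. As a result, the transport operator is almost skew-adjoint on such frequencies for a weighted $H^{-1/2}$ inner product, with an error that the damping can absorb. This gives $\norm{\zeta}_{H^{-1}}\le C\norm{L\zeta}_{L^2}$ for all $V$ near $v$, whatever their dynamics.

For existence we add a diffeomorphism that straightens $V$ to the unknowns. This device goes back to the theory of flows on tori \cite{Moser}, and Iooss and Plotnikov \cite{IP1,IP2} straightened the surface flow in their construction of inviscid doubly periodic gravity waves. See also \cite{CMT} for small divisors in a partially dissipative system. In the straightened coordinates the damping inverts \eqref{introL} with no arithmetic condition, and small divisors enter only through the diffeomorphism. We conclude by a Newton iteration with approximate inverses in the manner of Zehnder \cite{Zeh}.

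For nonexistence we change the force so that $V$ becomes a Morse--Smale field. The closure of the range of $L$ then has infinite codimension. The uniqueness estimate turns this linear obstruction into a nonlinear one.

\section{Problem reformulation}\label{sec:reform}

We refer to the first four equations of \eqref{main}, with $\eta$ prescribed, as the \emph{stress problem}. In this section we solve it and reduce \eqref{main} to an equation for $\eta$. Frequencies $\xi$ range over the dual lattice $\Gamma^*$.

\subsection{The flat layer and the regular velocities}

Let $\Omega_0=\T^2\times(-1,0)$. The linearization of the stress problem at \eqref{flat} is
\[
\cA_v(w,q)=\big(U_v\cdot\nabla w+w\cdot\nabla U_v-\Delta w+\nabla q,\ \di w,\ (\DD w-qI)e_3|_{y=0},\ w|_{y=-1}\big).
\]
For integers $j\ge2$ it maps $H^j(\Omega_0)\times H^{j-1}(\Omega_0)$ to
\[
H^{j-2}(\Omega_0)\times H^{j-1}(\Omega_0)\times H^{j-3/2}(\T^2)\times H^{j-1/2}(\T^2).
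\]
We use the classical fact that the Stokes operator $\cA_0$ is an isomorphism between these spaces; see \cite{ADN,Beale,KT}.

\begin{lem}\label{lem:R0}
The set $\cR_0$ of $v\in\R^2$ for which $\cA_v$ is an isomorphism is independent of $j$, is open, and contains $0$. For each $v\in\R^2$ the map $t\mapsto\cA_{tv}^{-1}$ is meromorphic on $\mathbb C$. If $\theta=0$, then $\cR_0=\R^2$.
\end{lem}
\begin{proof}
The difference $\cA_v-\cA_0$ is compact and linear in $v$. So $\cA_v$ has index zero, and its kernel consists of smooth functions. The first assertions follow from this and the analytic Fredholm theorem. If $\theta v=0$, then $U_v$ is constant, and $\cA_v(w,q)=(0,0,\phi,0)$ implies
\begin{equation}\label{energy}
\frac12\int_{\Omega_0}\abs{\DD w}^2=\int_{\T^2}\phi\cdot w(\cdot,0).
\end{equation}
For $\phi=0$, Korn's inequality gives $w=0$, and then $q=0$.
\end{proof}

The next identity is a variant of the Papkovich--Neuber representation. It shows that, to leading order, the normal velocity on $\Sigma$ depends only on the normal component of the traction. We put $\rho=y-\eta(x)$ and extend $N$ to $\Omega$ by $N=\nabla\rho$. Repeated indices are summed.

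\begin{lem}\label{lem:W}
Let $\eta\in C^6$, $u\in H^5(\Omega)$, $w\in H^3(\Omega)$ and $q\in H^2(\Omega)$ satisfy $\di u=0$ and
\begin{equation}\label{linNS}
u\cdot\nabla w+w\cdot\nabla u-\Delta w+\nabla q=0,\qquad\di w=0 .
\end{equation}
Then $W=w\cdot N-\frac12\rho q$ satisfies $W=w\cdot N$ on $\Sigma$, and
\begin{align}
\Delta W&=(u\cdot\nabla w+w\cdot\nabla u)\cdot N+2\p_iw\cdot\p_iN+w\cdot\Delta N-\tfrac12q\Delta\rho+\rho\,\p_iu_j\p_jw_i\quad\text{in }\Omega,\label{W1}\\
N\cdot\nabla W&=\tfrac12N\cdot(\DD w-qI)N+w\cdot(N\cdot\nabla N)\quad\text{on }\Sigma.\label{W2}
\end{align}
\end{lem}
\begin{proof}
The product rule gives \eqref{W2}, and also
\[
\Delta W=(\Delta w-\nabla q)\cdot N+2\p_iw\cdot\p_iN+w\cdot\Delta N-\tfrac12q\Delta\rho-\tfrac12\rho\Delta q.
\]
To obtain \eqref{W1}, insert the first equation of \eqref{linNS} and its divergence $\Delta q=-2\p_iu_j\p_jw_i$.
\end{proof}

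For $v\in\cR_0$ define
\begin{equation}\label{defKv}
K_v\zeta=-w_3(\cdot,0),\qquad\text{where}\quad\cA_v(w,q)=\big(0,0,\zeta(2\theta v-ge_3),0\big).
\end{equation}
This operator commutes with translations, so it is a Fourier multiplier. We denote its symbol by $m_v$. The divergence theorem gives $m_v(0)=0$.

\begin{dfn}\label{def:regular}
A velocity $v\in\cR_0\setminus\{0\}$ is regular if $iv\cdot\xi+m_v(\xi)\ne0$ for all $\xi\in\Gamma^*\setminus\{0\}$. The set of regular velocities is denoted by $\cR$.
\end{dfn}

\begin{lem}\label{lem:symbol}
Uniformly for $v$ in compact subsets of $\cR_0$, we have
\begin{equation}\label{asym}
m_v(\xi)=\frac{g}{2\abs\xi}+O(\abs\xi^{-2}).
\end{equation}
The set $\cR$ is open, has full measure, and contains all small $v\ne0$. If $\theta=0$, then $\cR=\R^2\setminus\{0\}$.
\end{lem}
\begin{proof}
Let $\zeta\in H^{5/2}(\T^2)$ have mean zero. In \eqref{defKv} we then have $(w,q)\in H^4\times H^3$. Lemma \ref{lem:W} gives
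\[
\Delta W=(U_v+y\p_yU_v)\cdot\nabla w_3\in H^3(\Omega_0),\qquad\p_yW(\cdot,0)=-\tfrac g2\zeta.
\]
The function $W+\frac g2\abs D^{-1}e^{y\abs D}\zeta$ has the same Laplacian and zero Neumann data on $\{y=0\}$, so it lies in $H^5$ near $\{y=0\}$. Taking its trace, we get $\norm{K_v\zeta-\frac g2\abs D^{-1}\zeta}_{H^{9/2}}\le C\norm\zeta_{H^{5/2}}$. This is \eqref{asym}.

If $\theta v=0$, then \eqref{energy} reads $g\int\zeta K_v\zeta=\frac12\int\abs{\DD w}^2$. The right side vanishes only if $w=0$, in which case $q$ and $\zeta$ are constant. Hence $\re m_v(\xi)>0$ for $\xi\neq0$. This settles the case $\theta=0$.

By \eqref{asym}, locally in $v$ only finitely many of the conditions in Definition \ref{def:regular} can fail. Each of them is open and holds at $v=0$. So $\cR$ is open and contains all small $v\neq0$. Finally, for fixed $v\ne0$ and $\xi\ne0$, the function $t\mapsto itv\cdot\xi+m_{tv}(\xi)$ is meromorphic and nonzero at $t=0$. Together with Lemma \ref{lem:R0}, this shows that the closed set $\R^2\setminus\cR$ meets each line through the origin in a countable set. It therefore has measure zero.
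\end{proof}

We now fix the compact set $\cC\subset\cR$. Let $\cC_1$ and $\cC_2$ be its closed neighborhoods of radii $d_0$ and $3d_0$, where $d_0>0$ is so small that $\cC_2\subset\cR$. In what follows $v\in\cC_2$, and all constants are uniform in such $v$. Using \eqref{asym} for large $\xi$ and compactness for the remaining $\xi$, we find $c_0>0$ such that
\begin{equation}\label{lower}
\abs{i\omega\cdot\xi+m_v(\xi)}\ge c_0\abs\xi^{-1}\qquad\text{for }\xi\in\Gamma^*\setminus\{0\}\text{ and }\omega\in\R^2\text{ with }\abs{\omega-v}\le c_0 .
\end{equation}

\subsection{Flattening}

It will be important to allow a change of horizontal coordinates in the flattening map. Let $k:\T^2\to\R^2$ be small, and set
\[
\Theta=\id+k,\qquad h=\Theta^{-1},\qquad J=\det(I+\nabla k),\qquad\text{where }(\nabla k)_{ij}=\p_jk_i.
\]
Define $\ff:\overline{\Omega}_0\to\overline\Omega$ and the tuple of coefficients $a$ by
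\begin{gather*}
\ff(x,z)=\big(h(x),\ z+(1+z)\eta(h(x))-z\beta(h(x))\big),\\
a=(h-\id,\ \eta\circ h,\ \beta\circ h,\ f\circ\ff,\ T\circ\ff).
\end{gather*}
We view $a$ as an element of the space $\XX$ of all such tuples of class $C^6$. Conversely, every small $a\in\XX$ determines $h$, $\eta$, $\beta$, and the values of $f$ and $T$ on $\overline\Omega$. We write
\[
\cE_s=\norm\eta_s+\norm k_s+\norm\fd_s .
\]
If $\cE_1$ is small, then \eqref{compose} gives
\begin{equation}\label{abound}
\norm a_s\le C_s\cE_s\qquad(s\ge1).
\end{equation}

Pulling back by $\ff$ replaces $\nabla$ with $\nabla_a=(\nabla\ff)^{-T}\nabla$, the function $\rho$ with $\tilde\rho=\ff_3(x,z)-\ff_3(x,0)$, and $N$ with $\nabla_a\tilde\rho$. All of these depend analytically on $a$, and they involve $x$ only through $a$. We call a function of $(a,v)$ \emph{admissible} if it is analytic near $\{0\}\times\cC_2$ and commutes with horizontal translations. Here translations act on operators by conjugation. Lemma \ref{lem:cov} converts admissibility into estimates for derivatives of all orders.

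\begin{lem}\label{lem:stress}
For small $a\in\XX$ the stress problem has a unique solution for which $(u,p)\circ\ff$ lies in a fixed small ball about $(U_v,-gz)$ in $H^5(\Omega_0)\times H^4(\Omega_0)$. The map $(a,v)\mapsto(u,p)\circ\ff$ is admissible. If $\eta$ and $\fd$ are smooth, then so is $(u,p)$.
\end{lem}
\begin{proof}
The pulled back equations define an analytic function of $(a,v,u\circ\ff,p\circ\ff)$ with values in the target space of $\cA_v$ for $j=5$. It vanishes at $(0,v,U_v,-gz)$, where its derivative in the last two arguments is $\cA_v$. We apply the analytic implicit function theorem and the compactness of $\cC_2$. Local uniqueness shows that the solution map commutes with translations. Smoothness follows from elliptic regularity \cite{ADN}.
\end{proof}

By local uniqueness, the solution $(u,p)$ in $\Omega$ does not depend on the small function $k$.

\subsection{Reformulation on the free surface}

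With $(u,p)$ as in Lemma \ref{lem:stress}, define $V(\eta,v,\fd)$ by \eqref{defV} and put
\[
\Phi(\eta,v,\fd)=u(\cdot,\eta)\cdot N .
\]
For small solutions, \eqref{main} is equivalent to
\begin{equation}\label{reduced}
\Phi(\eta,v,\fd)=0 .
\end{equation}
The total flux through the bed is $\pm(1-\theta)\int v\cdot\nabla\beta=0$, so $\Phi$ always has mean zero.

Until the end of Section \ref{sec:linear} we assume that
\begin{equation}\label{standing}
v\in\cC_2\quad\text{and}\quad\cE_r\le\delta_0 .
\end{equation}
Here $r\ge10$ is an absolute integer that we increase finitely many times, and $0<\delta_0\le\min\{1,c_0,d_0\}$ is a constant that we decrease finitely many times. Neither change affects statements already proved.

\begin{prop}\label{prop:Phi}
The map $(\eta,v,\fd)\mapsto(\Phi,V)$ is $C^2$ from the norm $\norm\cdot_r$ to the norm $\norm\cdot_0$, with bounded first and second derivatives. For smooth $\eta$ and $\fd$ and all $s\ge0$,
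\begin{equation}\label{tamePhi}
\norm\Phi_s+\norm{\p_v\Phi}_s+\norm{V-v}_s+\norm{\p_vV-I}_s\le C_s(\norm\eta_{s+r}+\norm\fd_{s+r}).
\end{equation}
\end{prop}
\begin{proof}
Take $k=0$. Since $r\ge10$, Taylor's formula shows that $(\eta,\fd)\mapsto a\in\XX$ is $C^2$ with bounded derivatives. This and Lemma \ref{lem:stress} give the first assertion. The four functions on the left of \eqref{tamePhi}, composed with $h$, are admissible with values in $H^2(\T^2)$ and vanish at $a=0$. So \eqref{tamePhi} follows from Lemma \ref{lem:cov} and \eqref{abound}.
\end{proof}

\section{Linear analysis}\label{sec:linear}

Throughout this section $\eta$, $k$ and $\fd$ are smooth and satisfy \eqref{standing}. Tame operators and the iterated commutators $\ad^\alpha$ are defined in Appendix \ref{app}.

\subsection{Structure of the linearized operator}

Let $\cT\sigma=J\,(\sigma\circ\Theta)$. This operator preserves the mean, and its inverse is $\cT^{-1}\zeta=(\det\nabla h)(\zeta\circ h)$.

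\begin{prop}\label{prop:structure}
We have
\begin{equation}\label{defL}
L\zeta:=-\p_\eta\Phi\,\zeta=\di(V\zeta)+K\zeta,
\end{equation}
where $K\zeta$ has mean zero. Moreover, $\cT^{-1}K\cT=K_v+R$, and for every multi-index $\alpha$,
\begin{equation}\label{Rbound}
\norm{\ad^\alpha R}_{H^t\to H^{t+1}}\le C_\alpha\cE_{\abs\alpha+r}\qquad(t=-1,0).
\end{equation}
The operator $\p_\eta V$ is tame, and it is uniformly bounded on $H^{-1}(\T^2)$.
\end{prop}
\begin{proof}
\emph{Step 1: the shape derivative.} Let $(w,q)$ be the derivative of $(u,p)$ with respect to $\eta$ in the direction $\zeta$, taken at a fixed point of space. It exists by Lemma \ref{lem:stress} and the chain rule, it solves \eqref{linNS}, and $w=0$ on the bed. Put $\cS=\DD u-pI-T$. Differentiating $\cS(x,\eta(x))N=0$, we obtain
\begin{equation}\label{traction}
(\DD w-qI)N=\cS(\nabla\zeta,0)-\zeta(\p_y\cS)N\quad\text{on }\Sigma.
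\end{equation}
The matrix $\cS$ is symmetric and $\cS N=0$ on $\Sigma$. Hence the normal component of \eqref{traction} contains no derivative of $\zeta$:
\begin{equation}\label{normal}
N\cdot(\DD w-qI)N=-\zeta\,N\cdot(\p_y\cS)N\quad\text{on }\Sigma.
\end{equation}
Incompressibility gives $\di V=-\p_yu\cdot N$ on $\Sigma$. Therefore
\[
\p_\eta\Phi\,\zeta=w\cdot N+\zeta\,\p_yu\cdot N-V\cdot\nabla\zeta=w\cdot N-\di(V\zeta).
\]
Thus \eqref{defL} holds, with
\begin{equation}\label{defK}
K\zeta=-(w\cdot N)|_\Sigma,\qquad\text{and}\qquad\p_\eta V\,\zeta=(w'+\zeta\,\p_yu')|_\Sigma .
\end{equation}
By the divergence theorem $K\zeta$ has mean zero.

\emph{Step 2: admissibility.} The linear problem for $(w,q)$ and the formulas \eqref{defK} make sense for every small $a\in\XX$. We claim that $\cT^{-1}K\cT$ is admissible with values in $\cL(H^{5/2},H^{7/2})$.

Let $\sigma\in H^{5/2}(\T^2)$ and $\zeta=\cT\sigma$, so that $\zeta\circ h=\sigma/\det\nabla h$. Pull the problem for $(w,q)$ back by $\ff$. By Lemma \ref{lem:stress}, the traces of $\cS$ and $\p_y\cS$ are admissible with values in the algebra $H^{5/2}(\T^2)$. So the right side of \eqref{traction} lies in $H^{3/2}$, and that of \eqref{normal} lies in $H^{5/2}$. The pulled back operator is a small analytic perturbation of $\cA_v$ with $j=3$. It follows that $\sigma\mapsto(w,q)\circ\ff$ is admissible with values in $\cL(H^{5/2},H^3\times H^2)$.

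Let $\widetilde W=W\circ\ff$, with $W$ as in Lemma \ref{lem:W}. By \eqref{W1}, \eqref{W2} and \eqref{normal}, the operators that send $\sigma$ to
\[
\widetilde W\in H^2(\Omega_0),\qquad\Delta_a\widetilde W\in H^2(\Omega_0),\qquad(\nabla_a\tilde\rho\cdot\nabla_a\widetilde W)|_{z=0}\in H^{5/2}(\T^2)
\]
are admissible, where $\Delta_a=\nabla_a\cdot\nabla_a$. Consider the mixed problem
\[
\psi\mapsto\big(\Delta_a\psi,\ (\nabla_a\tilde\rho\cdot\nabla_a\psi)|_{z=0},\ \psi|_{z=-1}\big).
\]
For $a=0$ it is an isomorphism from $H^j$ to $H^{j-2}\times H^{j-3/2}\times H^{j-1/2}$ for $j\ge2$; see for example \cite[Theorem 3.2]{NT}, with the two faces exchanged. For small $a$ and $j=2,3,4$ it therefore has an admissible inverse. Choose cutoffs $\chi_1(z)$ and $\chi_2(z)$ that equal one near $z=0$ and vanish near $z=-1$, with $\chi_1=1$ near the support of $\chi_2$. We apply the inverse first to the data of $\chi_1\widetilde W$ with $j=3$, and then to the data of $\chi_2\widetilde W$ with $j=4$. This shows that $\sigma\mapsto\chi_2\widetilde W\in H^4(\Omega_0)$ is admissible. Since $\cT^{-1}K\cT\sigma=-(\det\nabla h)\widetilde W(\cdot,0)$, the claim follows.

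\emph{Step 3: conclusion.} For $a=0$, the right side of \eqref{traction} is $\zeta(2\theta v-ge_3)$, so $K=K_v$. Now \eqref{Rbound} follows from Step 2, Lemma \ref{lem:cov} and \eqref{abound}.

Step 2 also shows that $\cT^{-1}(\p_\eta V)\cT$ is admissible with values in $\cL(H^{5/2},H^{5/2})$. Take $k=0$. By Lemma \ref{lem:cov}, $\p_\eta V$ is the sum of a bounded Fourier multiplier and an operator $Q$ with $\norm{\ad^\alpha Q}_{H^t\to H^t}\le C_\alpha\cE_{\abs\alpha+r}$ for $t=-1,0$. This gives the bound on $H^{-1}$. The Leibniz rule gives $\norm{Q\zeta}_{H^s}\le C_s\sum_{j\le s}\cE_{r+s-j}\norm\zeta_{H^j}$, and tameness follows from \eqref{mixed}.
\end{proof}

\subsection{An estimate valid for every surface flow}

The following estimate requires no arithmetic condition and no information on the orbits of $V$.

\begin{prop}\label{prop:apriori}
Every smooth $\zeta$ of mean zero satisfies $\norm\zeta_{H^{-1}}\le C\norm{L\zeta}_{L^2}$.
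\end{prop}
\begin{proof}
Take $k=0$, and write $(\cdot,\cdot)$ for the $L^2$ inner product. By \eqref{tamePhi}, after increasing $r$ we may assume that $V-v$ is $O(\delta_0)$ together with any fixed number of its derivatives. In particular $V$ does not vanish. Put
\[
P\zeta=\di(V\zeta),\qquad\Lambda=(1-\Delta)^{1/2},\qquad\mu=\abs V^{1/2},\qquad A=\mu\Lambda^{-1}\mu .
\]
The operator $A$ is symmetric and $P^*=-V\cdot\nabla$. Thus $2(P\zeta,A\zeta)=((AP+P^*A)\zeta,\zeta)$, where
\begin{equation}\label{commutator}
AP+P^*A=A\,(\di V)-(V\cdot\nabla\mu)\Lambda^{-1}\mu-\mu\Lambda^{-1}(V\cdot\nabla\mu)-\mu[V_j,\Lambda^{-1}]\p_j\,\mu
\end{equation}
and all functions act by multiplication. This is a pseudodifferential operator of order $-1$.

Let $M$ be the symmetric part of $\nabla V$, and let $\tau=V/\abs V$. Then $V\cdot\nabla\abs V=\abs V\,\tau\cdot M\tau$, and $[V_j,\Lambda^{-1}]\p_j$ has principal symbol $\xi\cdot M\xi/\abs\xi^3$. So the principal symbol of \eqref{commutator} is
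\[
b(x,\xi)=\frac{\abs V}{\abs\xi^3}\Big((\operatorname{tr}M-\tau\cdot M\tau)\abs\xi^2-\xi\cdot M\xi\Big).
\]
In the frame $(\tau,\tau^\perp)$ the expression in parentheses equals
\[
M_{22}\abs\xi^2-\xi\cdot M\xi=\xi_1\big((M_{22}-M_{11})\xi_1-2M_{12}\xi_2\big).
\]
Since $\abs V\xi_1=V\cdot\xi$, we conclude that
\[
b(x,\xi)=\frac{(V\cdot\xi)(Y\cdot\xi)}{\abs\xi^3},\qquad Y=(M_{22}-M_{11})\tau-2M_{12}\tau^\perp .
\]
This is also the principal symbol of $BP$, where $B=-(Y\cdot\nabla)\Lambda^{-3}$. Hence
\[
AP+P^*A=BP+E,
\]
where $B$ and $E$ have order $-2$. The operator $B$ and each term of \eqref{commutator} are linear in $V-v$, with coefficients that are smooth functions of $V$. The remainder estimates of the symbolic calculus involve only finitely many derivatives, so $B$ and $E$ have norm $O(\delta_0)$ from $H^{-1}$ to $H^1$. By \eqref{asym} and \eqref{Rbound}, $K$ is bounded from $H^{-1}$ to $L^2$. Using $P=L-K$, we obtain
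\begin{equation}\label{ap1}
\abs{(P\zeta,A\zeta)}\le C\delta_0\big(\norm{L\zeta}_{L^2}+\norm\zeta_{H^{-1}}\big)\norm\zeta_{H^{-1}} .
\end{equation}

Next, $A-\abs v\Lambda^{-1}$ and $K-K_v$ have norm $O(\delta_0)$ from $H^{-1}$ to $L^2$. By \eqref{asym} there are $c>0$ and a projection $\Pi$ onto a fixed finite set of nonzero frequencies such that
\begin{equation}\label{ap2}
(K\zeta,A\zeta)\ge(c-C\delta_0)\norm\zeta_{H^{-1}}^2-C\norm{\Pi\zeta}_{L^2}^2 .
\end{equation}
On these frequencies we use \eqref{lower} with $\omega=v$:
\begin{equation}\label{ap3}
\norm{\Pi\zeta}_{L^2}\le C\norm{\Pi(v\cdot\nabla+K_v)\zeta}_{L^2}\le C\norm{L\zeta}_{L^2}+C\delta_0\norm\zeta_{H^{-1}} .
\end{equation}
Finally, $\abs{(L\zeta,A\zeta)}\le C\norm{L\zeta}_{L^2}\norm\zeta_{H^{-1}}$. Combining this with \eqref{ap1}--\eqref{ap3} yields
\[
(c-C\delta_0)\norm\zeta_{H^{-1}}^2\le C\norm{L\zeta}_{L^2}\norm\zeta_{H^{-1}}+C\norm{L\zeta}_{L^2}^2,
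\]
which proves the estimate for small $\delta_0$.
\end{proof}

\subsection{Inversion along a straightened flow}

Let $\omega\in\R^2$ satisfy $\abs{\omega-v}\le\delta_0$, and set
\[
V_k=(I+\nabla k)^{-1}\omega,\qquad L_k\zeta=\di(V_k\zeta)+K\zeta .
\]
The chain rule and the Piola identity give
\begin{equation}\label{conj}
V_k\cdot\nabla(\sigma\circ\Theta)=(\omega\cdot\nabla\sigma)\circ\Theta,\qquad\di(JV_k)=0 .
\end{equation}

\begin{prop}\label{prop:inverse}
The operator $L_k$ is invertible on the smooth functions of mean zero, and $L_k^{-1}$ is tame, uniformly in $\omega$.
\end{prop}
\begin{proof}
We work on functions of mean zero. By \eqref{conj} and Proposition \ref{prop:structure}, $\cT^{-1}L_k\cT=L_*+R$, where $L_*=\omega\cdot\nabla+K_v$. By \eqref{lower}, the multiplier $L_*^{-1}$ maps $H^{s+1}$ to $H^s$. By \eqref{Rbound}, the operator $G=L_*^{-1}R$ satisfies $\norm{\ad^\alpha G}_{L^2\to L^2}\le C_\alpha\cE_{\abs\alpha+r}$. In particular $\norm G_{L^2\to L^2}\le1/2$ for small $\delta_0$.

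For smooth $\phi$, the equation $(L_*+R)\sigma=\phi$ thus has the unique solution $\sigma=(I+G)^{-1}L_*^{-1}\phi$ in $L^2$. The translates of $G$ depend smoothly on the translation in operator norm. Hence the translates of $\sigma$ depend smoothly on it in $L^2$, which means that $\sigma$ is smooth. Differentiating $(I+G)\sigma=L_*^{-1}\phi$ and inverting $I+G$ on $L^2$, we find
\[
\norm\sigma_{H^s}\le C_s\Big(\norm\phi_{H^{s+1}}+\sum_{j<s}\cE_{r+s-j}\norm\sigma_{H^j}\Big).
\]
By \eqref{mixed} this implies $\norm\sigma_{H^s}\le C_s(\norm\phi_{H^{s+1}}+\cE_{s+r}\norm\phi_{H^1})$. The operators $\cT$ and $\cT^{-1}$ are tame, so the proof is complete.
\end{proof}

\subsection{An approximate inverse for the coupled system}

Let $0<\gamma\le1$, and let $\omega\in\cC_1$ satisfy
\begin{equation}\label{dioph}
\abs{\omega\cdot\xi}\ge\gamma\abs\xi^{-2}\qquad\text{for all }\xi\in\Gamma^*\setminus\{0\}.
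\end{equation}
For fixed $\omega$ and $\fd$ we take as unknown $X=(\eta,k,v-\omega)$, with $\eta$ of mean zero, and we define
\begin{equation}\label{defF}
F(X)=(F_1,F_2)=\big(\Phi(\eta,v,\fd),\ (I+\nabla k)V(\eta,v,\fd)-\omega\big).
\end{equation}
A zero of $F$ is a solution of \eqref{reduced} whose surface velocity is conjugated to $\omega$ by $\Theta$. Put
\[
\norm X_s=\norm\eta_s+\norm k_s+\abs{v-\omega},\qquad\cB_s(X)=\norm X_s+\norm\fd_s .
\]
If $\cB_r(X)\le\delta_0$, then \eqref{standing} holds, and Proposition \ref{prop:Phi} gives
\begin{equation}\label{Fbounds}
\norm{F(X)}_s\le C_s\cB_{s+r}(X),\qquad\norm{dF(X)Z}_0\le C\norm Z_r,\qquad\norm{d^2F(X)(Z,Z)}_0\le C\norm Z_r^2 .
\end{equation}

\begin{prop}\label{prop:approx}
If $X$ is smooth and $\cB_r(X)\le\delta_0$, then there is a smooth $Z=(\zeta,\ell,c)$, with $\zeta$ of mean zero and $c\in\R^2$, such that
\begin{gather}
\norm Z_s\le C_s\gamma^{-1}\big(\norm{F(X)}_{s+r}+\cB_{s+r}(X)\norm{F(X)}_r\big)\qquad(s\ge0),\label{Z1}\\
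\norm{F(X)+dF(X)Z}_0\le C\norm{F(X)}_r\norm Z_r .\label{Z2}
\end{gather}
The constants do not depend on $\omega$ or $\gamma$.
\end{prop}
\begin{proof}
In the equation $dF(X)Z=-F(X)$ we replace $V$ by $V_k$ in the two transport terms. This gives
\begin{equation}\label{system}
L_k\zeta=F_1+\p_v\Phi\,c,\qquad V_k\cdot\nabla\ell=-\Psi,\qquad\Psi:=F_2+(I+\nabla k)(\p_\eta V\,\zeta+\p_vV\,c).
\end{equation}
The right side of the first equation has mean zero, so Proposition \ref{prop:inverse} determines $\zeta$ in terms of $c$. By \eqref{conj}, the second equation reads $\omega\cdot\nabla(\ell\circ h)=-\Psi\circ h$. It is solvable exactly when $\langle J\Psi\rangle=0$, where $\langle\cdot\rangle$ denotes the mean over $\T^2$. This condition is an affine equation for $c$ with matrix
\[
\big\langle J(I+\nabla k)\big(\p_vV+\p_\eta V\,L_k^{-1}\p_v\Phi\big)\big\rangle=I+O(\delta_0).
\]
Here we used \eqref{tamePhi} and the tameness of $\p_\eta V$ and $L_k^{-1}$, and increased $r$. Thus $c$, $\zeta$ and $\Psi$ are obtained from $F(X)$ by tame linear maps. By \eqref{dioph}, $\gamma(\omega\cdot\nabla)^{-1}$ is tame on functions of mean zero. This determines $\ell$ and proves \eqref{Z1}. Finally,
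\[
F(X)+dF(X)Z=\big(-\di((V-V_k)\zeta),\ (V-V_k)\cdot\nabla\ell\big),\qquad V-V_k=(I+\nabla k)^{-1}F_2,
\]
which gives \eqref{Z2}.
\end{proof}

\section{Nonlinear analysis: uniqueness and existence}\label{sec:nonlinear}

The numbers $r$ and $\delta_0$ are now fixed. We set
\[
b_1=4r+3,\qquad b_2=9r+4,\qquad b_3=4b_2+2,
\]
and we prove Theorem \ref{thm:exist} with $n=4r$, $n'=2b_3$ and $\kappa=1/(b_3+1)$.

\subsection{Uniqueness}

Since $n\ge3r+8$, Sobolev embedding and interpolation give
\begin{equation}\label{interp}
\norm\zeta_r\le C\norm\zeta_{H^{r+2}}\le C\norm\zeta_{H^{-1}}^{2/3}\norm\zeta_{H^{3r+8}}^{1/3}\le C\norm\zeta_{H^{-1}}^{2/3}\norm\zeta_n^{1/3}.
\end{equation}

\begin{prop}\label{prop:stab}
There is $\delta_1\in(0,\delta_0/2)$ such that if $v\in\cC_2$, $\fd$ is smooth, $\eta_1$ and $\eta_2$ have mean zero, and $\norm{\eta_1}_n,\norm{\eta_2}_n,\norm\fd_n\le\delta_1$, then
\begin{equation}\label{stab}
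\norm{\eta_2-\eta_1}_{H^{-1}}\le C\norm{\Phi(\eta_2,v,\fd)-\Phi(\eta_1,v,\fd)}_0 .
\end{equation}
\end{prop}
\begin{proof}
Mollification does not increase $\norm{\eta_j}_n$ and converges in $\norm\cdot_r$. So we may assume that $\eta_1$ and $\eta_2$ are smooth. Let $\zeta=\eta_2-\eta_1$, and let $L$ be the operator \eqref{defL} at $\eta_1$. Propositions \ref{prop:apriori} and \ref{prop:Phi} give
\[
\norm\zeta_{H^{-1}}\le C\norm{L\zeta}_0\le C\norm{\Phi(\eta_2,v,\fd)-\Phi(\eta_1,v,\fd)}_0+C\norm\zeta_r^2 .
\]
By \eqref{interp}, $\norm\zeta_r^2\le C\delta_1\norm\zeta_{H^{-1}}$. For small $\delta_1$ the last term is absorbed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}(1)]
Choose $\delta\in(0,\delta_1)$ so small that, when $\norm\fd_n<\delta$, every solution of the stress problem of size less than $\delta$ lies in the uniqueness ball of Lemma \ref{lem:stress}. A small solution of \eqref{main} is then determined by $\eta$, and $\eta$ solves \eqref{reduced}. For two small solutions, \eqref{stab} and Proposition \ref{prop:Phi} give
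\[
\norm{\eta_2-\eta_1}_{H^{-1}}\le C\norm{\Phi(\eta_2,v,\fd_1)-\Phi(\eta_2,v,\fd_2)}_0\le C\norm{\fd_1-\fd_2}_n .\qedhere
\]
\end{proof}

\subsection{Solutions with a prescribed frequency}

\begin{prop}\label{prop:NM}
Let $\fd$ be smooth, with $\ep=\norm\fd_{n'}>0$ sufficiently small, and let $\gamma=\ep^\kappa$. For every $\omega\in\cC_1$ satisfying \eqref{dioph} there is a smooth $X$ with $F(X)=0$ and $\cB_n(X)\le\ep^{1/2}$.
\end{prop}
\begin{proof}
Set $\lambda_0=\gamma^{-1}\ge2$ and $\lambda_{j+1}=\lambda_j^{3/2}$, so that $\ep=\lambda_0^{-b_3-1}$. Define
\[
X_0=0,\qquad X_{j+1}=X_j+S_{\lambda_j}Z_j,
\]
where $Z_j$ is given by Proposition \ref{prop:approx} at $X_j$ and $S_\lambda$ is the smoothing operator of \eqref{smoothing}. We prove by induction that
\begin{equation}\label{induction}
\cB_{4r}(X_j)\le\ep^{1/2},\qquad\norm{F(X_j)}_0\le\lambda_j^{-b_3}.
\end{equation}
For $j=0$ this follows from \eqref{Fbounds} when $\ep$ is small. Assume that it holds up to the index $j$. The constants below do not depend on $j$ or $\ep$.

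\emph{High norms.} For $i\le j$, \eqref{Fbounds} and \eqref{Z1} give
\begin{equation}\label{Zhigh}
\norm{Z_i}_s\le C_s\lambda_i\,\cB_{s+2r}(X_i).
\end{equation}
Hence $\cB_s(X_{i+1})\le C_s\lambda_i^{2r+1}\cB_s(X_i)$ for $s\ge2r$. We have $\prod_{l<i}\lambda_l\le\lambda_i^2$. Also $(C_s)^i\le C_s'\lambda_i$, because $\lambda_i\ge2^{(3/2)^i}$. Therefore
\begin{equation}\label{growth}
\cB_s(X_i)\le C_s'\lambda_i^{b_1}\norm\fd_s\qquad(s\ge2r,\ i\le j+1),
\end{equation}
with an exponent that is independent of $s$.

\emph{Low norms.} By \eqref{Fbounds} and \eqref{growth}, $\norm{F(X_j)}_{n'-r}\le C\lambda_j^{b_1}\le C\lambda_j^{n'-r-b_3}$. Interpolating with \eqref{induction}, we get $\norm{F(X_j)}_s\le C\lambda_j^{s-b_3}$ for $0\le s\le n'-r$. We insert this and \eqref{growth} into \eqref{Z1}. Since $b_2=1+5r+b_1$, the result is
\begin{equation}\label{Zlow}
\norm{Z_j}_{4r}+\norm{F(X_j)}_r\le C\lambda_j^{b_2-b_3}.
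\end{equation}
The same bound holds for the earlier indices. Thus $\cB_{4r}(X_{j+1})\le\ep+C\lambda_0^{b_2-b_3}$. This is at most $\ep^{1/2}$ for small $\ep$, because $b_3-b_2>(b_3+1)/2$.

\emph{The new error.} By \eqref{smoothing}, \eqref{Zhigh} and \eqref{growth},
\[
\norm{Z_j-S_{\lambda_j}Z_j}_r\le C\lambda_j^{3r-n'}\norm{Z_j}_{n'-2r}\le C\lambda_j^{b_2-2b_3}.
\]
Taylor's formula, \eqref{Fbounds}, \eqref{Z2} and \eqref{Zlow} now give
\begin{align*}
\norm{F(X_{j+1})}_0&\le\norm{F(X_j)+dF(X_j)Z_j}_0+C\norm{Z_j-S_{\lambda_j}Z_j}_r+C\norm{Z_j}_r^2\\
&\le C\lambda_j^{2b_2-2b_3}=C\lambda_j^{-1}\lambda_{j+1}^{-b_3}.
\end{align*}
For small $\ep$ this closes the induction.

By \eqref{Zlow} and \eqref{growth}, the increment $X_{j+1}-X_j$ is $O(\lambda_j^{b_2-b_3})$ in $\norm\cdot_0$ and $O(\lambda_j^{3b_1/2})$ in every norm $\norm\cdot_s$. By interpolation, $X_j$ converges in $C^\infty$. The limit has the required properties by \eqref{induction}.
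\end{proof}

\subsection{The set of velocities: proof of the existence theorem}

Proposition \ref{prop:NM} prescribes $\omega$ and produces $v$. It remains to show that most velocities arise in this way.

\begin{proof}[Proof of Theorem \ref{thm:exist}(2)]
Let $\cO$ be the compact set of $\omega\in\cC_1$ that satisfy \eqref{dioph} with $\gamma=\ep^\kappa$. Each $\xi\ne0$ excludes a strip of width $2\gamma\abs\xi^{-3}$, so $\abs{\cC_1\setminus\cO}\le C\gamma$. For $\omega\in\cO$, let $v=\omega+\psi(\omega)$ be the velocity given by Proposition \ref{prop:NM}. Then $\abs\psi\le\ep^{1/2}$.

We claim that $\psi$ has Lipschitz constant at most $1/2$ when $\ep$ is small. Let $\omega_1,\omega_2\in\cO$, and label the corresponding objects by $1$ and $2$. If $\abs{\omega_1-\omega_2}\ge d_0$, the bound on $\abs\psi$ suffices. Otherwise the segment from $v_1$ to $v_2$ lies in $\cC_2$. Put $c=v_2-v_1$ and $\zeta=\eta_2-\eta_1$. By \eqref{stab} and \eqref{tamePhi},
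\[
\norm\zeta_{H^{-1}}\le C\norm{\Phi(\eta_2,v_1,\fd)-\Phi(\eta_2,v_2,\fd)}_0\le C\ep^{1/2}\abs c .
\]
By \eqref{tamePhi} again, $\norm{V_2-V(\eta_2,v_1,\fd)-c}_0\le C\ep^{1/2}\abs c$. Taylor's formula, the $H^{-1}$ bound for $\p_\eta V$, and \eqref{interp} give
\[
\norm{V(\eta_2,v_1,\fd)-V_1}_{H^{-1}}\le C\norm\zeta_{H^{-1}}+C\norm\zeta_r^2\le C\norm\zeta_{H^{-1}} .
\]
Consequently
\begin{equation}\label{Vdiff}
\norm{V_2-V_1-c}_{H^{-1}}\le C\ep^{1/2}\abs c .
\end{equation}
We have $(I+\nabla k_j)V_j=\omega_j$ and $\langle J_2\rangle=1$. Moreover $\di(J_2V_2)=0$ by \eqref{conj}, so $\langle J_2(\nabla k_j)V_2\rangle=0$ for $j=1,2$. It follows that
\[
\omega_2-\omega_1=\big\langle J_2(I+\nabla k_1)(V_2-V_1)\big\rangle .
\]
Since $\norm{J_2(I+\nabla k_1)-I}_1\le C\ep^{1/2}$, the estimate \eqref{Vdiff} yields $\abs{\omega_2-\omega_1-c}\le C\ep^{1/2}\abs c$. The left side equals $\abs{\psi(\omega_2)-\psi(\omega_1)}$, and the claim follows.

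By Kirszbraun's theorem, followed by projection onto a disc, $\psi$ extends to $\R^2$ with Lipschitz constant at most $1/2$ and $\abs\psi\le\ep^{1/2}\le d_0$. Then $\id+\psi$ is a bijection of $\R^2$ with Lipschitz constant at most $3/2$, and the preimage of $\cC$ lies in $\cC_1$. The compact set $\cG=\cC\cap(\id+\psi)(\cO)$ therefore satisfies
\[
\abs{\cC\setminus\cG}\le\abs{(\id+\psi)(\cC_1\setminus\cO)}\le C\ep^\kappa .
\]
For $v\in\cG$ we have a smooth solution of \eqref{reduced} with $\norm\eta_n\le\ep^{1/2}$ and $(\nabla\Theta)V=\omega$. By Lemma \ref{lem:stress} it gives a smooth solution of \eqref{main} of size at most $C\ep^{1/2}$. This is less than $\delta$ if $\ep_0$ is small enough.
\end{proof}

\section{Generic nonexistence}\label{sec:non}

\subsection{Changing the surface velocity by a force}

We first show that any small change of the velocity on $\Sigma$ with zero total flux can be produced by a change of $f$.

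\begin{lem}\label{lem:force}
Let $(\eta,u,p)$ be a small smooth solution of \eqref{main} for $(v,\fd)\in\cC\times\cD$, where $\fd=(f,T,\beta)$, and let $V$ be its surface velocity. There is a continuous polynomial map $(Y_0,Y_1)\mapsto\tilde f$ of degree at most two, from pairs of smooth vector fields on $\T^2$ to smooth forces, which sends $(0,0)$ to $f$ and has the following property. If $(Y_0,Y_1)$ is close to zero in $C^\infty$, then $\tilde\fd=(\tilde f,T,\beta)\in\cD$, the solution of the stress problem for $(\eta,v,\tilde\fd)$ has size less than $\delta$, and
\[
\Phi(\eta,v,\tilde\fd)=-\di Y_0,\qquad V(\eta,v,\tilde\fd)=V+Y_1 .
\]
\end{lem}
\begin{proof}
Let $\chi(y)$ be smooth, equal to one for $y\ge-1/2$ and to zero for $y\le-3/4$. For a vector field $Y_2$ on $\T^2$ to be chosen, put
\[
Q=\chi(y)\big(Y_0+\rho Y_1+\rho^2Y_2\big),\qquad w=(\p_yQ,-\di_xQ).
\]
Then $\di w=0$, and $w$ vanishes near the bed. On $\Sigma$ we have $w'=Y_1$ and
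\[
w\cdot N=-\di\big(Q(x,\eta(x))\big)=-\di Y_0 .
\]
The part of $w$ that involves $Y_2$ is $2\rho\overline Y_2+O(\rho^2)$, where $\overline Y_2=(Y_2,Y_2\cdot\nabla\eta)$ is tangent to $\Sigma$. Its contribution to $(\DD w)N$ on $\Sigma$ is $2\abs N^2\overline Y_2$. So there is a unique $Y_2$ for which $(\DD w)N$ is parallel to $N$ on $\Sigma$. We then define $q=q(x)$ by $(\DD w)N=qN$ on $\Sigma$. The pair $(w,q)$ depends linearly and continuously on $(Y_0,Y_1)$.

Extend $u$ smoothly to $\T^2\times[-2,1]$ and set
\[
\tilde f=f+u\cdot\nabla w+w\cdot\nabla u+w\cdot\nabla w-\Delta w+\nabla q .
\]
Then $(u+w,p+q)$ solves the stress problem with data $\tilde\fd$. For small $(Y_0,Y_1)$ we have $\tilde\fd\in\cD$, and the size of this solution is less than $\delta$. By the choice of $\delta$, it is the solution of Lemma \ref{lem:stress}.
\end{proof}

\subsection{The linearized operator for a Morse--Smale flow}

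A smooth vector field on $\T^2$ without zeros is \emph{Morse--Smale} if it has finitely many closed orbits, all of them hyperbolic, and every other orbit tends to an attracting closed orbit in forward time and to a repelling one in backward time. By Peixoto's theorem (\cite{Peix}; see also \cite[Chapter 4]{PdM}), such fields are dense in the $C^\infty$ topology among the vector fields on $\T^2$ without zeros.

\begin{lem}\label{lem:MS}
Let $V$ be a Morse--Smale field on $\T^2$ without zeros, let $P\zeta=\di(V\zeta)$, and let $K$ be a compact operator on $L^2(\T^2)$. Then the closure of $(P+K)C^\infty(\T^2)$ has infinite codimension in $L^2(\T^2)$.
\end{lem}
\begin{proof}
We first construct a smooth function $\mu$ such that
\begin{equation}\label{giroux}
\mu\di V-V\cdot\nabla\mu\ge\tfrac12 .
\end{equation}
The existence of such a function is known from Giroux's work on convex surfaces \cite{Gir}; we include a short proof. Let $\varphi_t$ be the flow of $V$, let $j_t=\det\nabla\varphi_t$, and put $\mathcal U_t\chi=(\chi\circ\varphi_t)/j_t$. This is a group with generator $V\cdot\nabla-\di V$. Take a smooth partition of unity $1=\chi_++\chi_-$ such that $\chi_+$ vanishes near the attracting closed orbits and $\chi_-$ vanishes near the repelling ones. Define
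\[
\mu=\int_0^{t_0}\mathcal U_t\chi_+\,dt-\int_{-t_0}^0\mathcal U_t\chi_-\,dt .
\]
Then $\mu\di V-V\cdot\nabla\mu=1-\mathcal U_{t_0}\chi_+-\mathcal U_{-t_0}\chi_-$. Note that $\sup\mathcal U_{t_0}\chi_+=\sup(\chi_+j_{-t_0})$. In backward time the compact support of $\chi_+$ converges uniformly to the union of the repelling orbits, near which the backward flow contracts area exponentially. Hence $\mathcal U_{t_0}\chi_+\to0$ uniformly as $t_0\to\infty$. The same holds for $\mathcal U_{-t_0}\chi_-$, and \eqref{giroux} follows for large $t_0$.

For smooth $\zeta$, integration by parts and \eqref{giroux} give
\[
\int\mu\zeta\,P\zeta=\frac12\int(\mu\di V-V\cdot\nabla\mu)\zeta^2\ge\frac14\norm\zeta_{L^2}^2 .
\]
So $\norm\zeta_{L^2}\le C\norm{P\zeta}_{L^2}$. Let $\mathbb H$ be the completion of $C^\infty(\T^2)$ in the norm $\norm{P\zeta}_{L^2}$. Then $P$ extends to an isometry from $\mathbb H$ into $L^2$, and $K$ extends to a compact operator from $\mathbb H$ to $L^2$.

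Let $\psi$ be a bounded measurable function that is invariant under the flow. For smooth $\zeta$, the integral $\int\psi\,(\zeta\circ\varphi_t)j_t$ is independent of $t$. Differentiating at $t=0$ gives $\int\psi\,P\zeta=0$. Now choose a short segment, transverse to $V$ and near an attracting closed orbit, that each orbit meets at most once. The orbits through disjoint open subsegments fill disjoint open sets. The indicator functions of these sets provide infinitely many linearly independent $\psi$. Hence $P:\mathbb H\to L^2$ is semi-Fredholm of index $-\infty$. A compact perturbation of a semi-Fredholm operator is semi-Fredholm with the same index \cite[Theorem IV.5.26]{Kato}. So $(P+K)\mathbb H$ is closed and has infinite codimension.
\end{proof}

\subsection{Proof of the nonexistence theorem}

\begin{proof}[Proof of Theorem \ref{thm:non}]
Let $\cN$ be the set of $(v,\fd)\in\cC\times\cD$ for which \eqref{reduced} has no solution $\eta$ of mean zero with $\norm\eta_n\le\delta_1$. Its complement is relatively closed, by the Arzel\`a--Ascoli theorem and Proposition \ref{prop:Phi}. Since $\delta<\delta_1$, the first assertion holds.

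Suppose that $(\eta,u,p)$ is a small smooth solution for $(v,\fd)$. Its surface velocity $V$ has no zeros. We apply Lemma \ref{lem:force} with $Y_0=0$ and with $Y_1$ given by Peixoto's theorem. After a change of $f$ that is arbitrarily small in $C^\infty$, we still have a small smooth solution, and its surface velocity is Morse--Smale. So it suffices to prove the second assertion when $V$ is Morse--Smale.

Let $L$ be the operator \eqref{defL} at this solution, and let $\mathbb Y$ be the closure of $LC^\infty(\T^2)$ in $L^2$. The operator $K$ maps $L^2$ to $H^1$, so Lemma \ref{lem:MS} shows that $\mathbb Y$ has infinite codimension. Hence there is a smooth $\phi$ of mean zero with $\phi\notin\mathbb Y$. Write $\phi=-\di Y_0$ and apply Lemma \ref{lem:force} to $(tY_0,0)$. For small $t$ we obtain data $\fd_t=(f_t,T,\beta)\in\cD$ such that
\[
f_t=f+O(t)\ \text{ in }C^\infty,\qquad\Phi(\eta,v,\fd_t)=t\phi .
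\]

We claim that $(v,\fd_t)\in\cN$ for all small $t\ne0$. If not, then along a sequence of nonzero $t\to0$ there are $\eta_t$ of mean zero with $\norm{\eta_t}_n\le\delta_1$ and $\Phi(\eta_t,v,\fd_t)=0$. Put $\zeta_t=\eta_t-\eta$. Proposition \ref{prop:stab}, applied with the data $\fd_t$, gives $\norm{\zeta_t}_{H^{-1}}\le C\abs t$. By \eqref{interp}, $\norm{\zeta_t}_r\le C\abs t^{2/3}$. We expand $\Phi(\cdot,v,\fd_t)$ at $\eta$ and use Proposition \ref{prop:Phi} to obtain
\[
\norm{t\phi-L\zeta_t}_0\le C\big(\abs t\norm{\zeta_t}_r+\norm{\zeta_t}_r^2\big)\le C\abs t^{4/3}.
\]
Mollifying $\zeta_t$ shows that $L\zeta_t\in\mathbb Y$. Dividing by $t$ and letting $t\to0$, we conclude that $\phi\in\mathbb Y$. This contradiction proves the claim, and with it the second assertion.

For fixed $(v,T,\beta)$, the two assertions show that the forces with a small smooth solution lie in the boundary of the open set $\{f:(v,f,T,\beta)\in\cN\}$. The boundary of an open set is nowhere dense.
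\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{thm:non}, the pairs $(v,\fd)$ that admit a small smooth solution lie in the boundary of $\cN$. They thus form a nowhere dense subset of $\cC\times\cD$. By the Kuratowski--Ulam theorem \cite[Chapter 15]{Oxt}, the slice of this set at $\fd$ is nowhere dense in $\cC$ for all $\fd$ outside a meager set. The statement about measure is Theorem \ref{thm:exist}(2).
\end{proof}

\appendix

\section{Analytic tools}\label{app}

\subsection{Tame estimates}

We use the following standard facts; see \cite[Part II]{Ham}. The norms $\norm\cdot_s$ satisfy the interpolation inequalities
\[
\norm\phi_j^{\,l-i}\le C\norm\phi_i^{\,l-j}\norm\phi_l^{\,j-i}\qquad(i\le j\le l)
\]
and the product estimate $\norm{\phi\psi}_s\le C_s(\norm\phi_s\norm\psi_0+\norm\phi_0\norm\psi_s)$. If $\Psi$ is a diffeomorphism with $\norm{\Psi-\id}_1$ small, then for $s\ge1$,
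\begin{equation}\label{compose}
\norm{\phi\circ\Psi}_s\le C_s\big(\norm\phi_s+\norm{\Psi-\id}_s\norm\phi_1\big),\qquad\norm{\Psi^{-1}-\id}_s\le C_s\norm{\Psi-\id}_s .
\end{equation}
Let $S_\lambda=\chi(D/\lambda)$, where $\chi\in C_c^\infty(\R^2)$ is real, even, and equal to one near the origin. This operator preserves constants and means. For $\lambda\ge1$ and $s\le s'$,
\begin{equation}\label{smoothing}
\norm{S_\lambda\phi}_{s'}\le C_{s'}\lambda^{s'-s}\norm\phi_s,\qquad\norm{\phi-S_\lambda\phi}_s\le C_{s'}\lambda^{s-s'}\norm\phi_{s'} .
\end{equation}
If $\cE_r\le1$ and $0\le j<s$, then interpolation and Young's inequality give, for every $\nu>0$,
\begin{equation}\label{mixed}
\cE_{r+s-j}\norm\phi_{H^j}\le C_s\big(\cE_{r+s}\norm\phi_{L^2}\big)^{1-j/s}\norm\phi_{H^s}^{j/s}\le\nu\norm\phi_{H^s}+C_{s,\nu}\,\cE_{r+s}\norm\phi_{L^2}.
\end{equation}

\begin{dfn}
A linear operator $\mathcal M$ that depends on $(\eta,k,v,\omega,\fd)$ is tame if there are $r$ and $\delta_0$ such that \eqref{standing} implies
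\[
\norm{\mathcal M\phi}_s\le C_s\big(\norm\phi_{s+r}+\cE_{s+r}\norm\phi_r\big)\qquad\text{for all }s\ge0 .
\]
Vectors in $\R^2$ are regarded as constant functions.
\end{dfn}

Sums and compositions of tame operators are tame, with a larger $r$. By Sobolev embedding, one may equally use $H^s$ norms for $\phi$ and $\mathcal M\phi$. Composition with $\Theta$ or $h$ is tame, and so is multiplication by a smooth function of $\nabla k$ or $\nabla h$, or by any of the functions in \eqref{tamePhi}.

\subsection{Maps that commute with translations}

The last lemma deduces estimates of all orders from analyticity at one level of regularity. It is a quantitative form of a familiar use of symmetry; compare \cite{EM}. For an operator $G$ on $\T^2$ we write $\ad_iG=[\p_i,G]$ and $\ad^\alpha=\ad_1^{\alpha_1}\ad_2^{\alpha_2}$.

\begin{lem}\label{lem:cov}
Let $G(a,v)$ be admissible, and put $G_1=G(a,v)-G(0,v)$. The following hold for $v\in\cC_2$, for all smooth $a$ in a fixed small ball of $\XX$, and for all $\alpha$.
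\begin{enumerate}
\item If $G$ takes values in $H^t(\T^2)$, then $\norm{\p^\alpha G_1}_{H^t}\le C_\alpha\norm a_{6+\abs\alpha}$.
\item If $G$ takes values in $\cL(H^{5/2},H^{5/2+l})$, then
\[
\norm{\ad^\alpha G_1}_{H^t\to H^{t+l}}\le C_\alpha\norm a_{10+\abs\alpha}\qquad(-3/2\le t\le5/2).
\]
\end{enumerate}
\end{lem}
\begin{proof}
By analyticity and the compactness of $\cC_2$, there is a ball of $\XX$ on which each derivative of $G$ is bounded. Let $\tau_b$ denote horizontal translation by $b\in\R^2$. For smooth $a$ the map $b\mapsto\tau_ba\in\XX$ is smooth, and $\tau_bG_1=G(\tau_ba,v)-G(0,v)$. Apply $\p_b^\alpha$ at $b=0$, with $\alpha\ne0$. The left side becomes $\p^\alpha G_1$ in the first case and $\ad^\alpha G_1$ in the second. By the chain rule, the right side is bounded by a finite sum of terms
\[
C\prod_{i=1}^{i_0}\norm a_{6+j_i},\qquad j_i\ge1,\qquad j_1+\dots+j_{i_0}=\abs\alpha .
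\]
By interpolation each term is at most $C\norm a_6^{i_0-1}\norm a_{6+\abs\alpha}$. For $\alpha=0$ we use the mean value theorem instead. This proves (1). It also proves (2) for $t=5/2$, with $\norm a_{6+\abs\alpha}$ on the right.

Any $\zeta\in H^{t-1}$ can be written as $\zeta=\zeta_0+\p_1\zeta_1+\p_2\zeta_2$, where $\zeta_0=(1-\Delta)^{-1}\zeta$ and $\zeta_i=-\p_i\zeta_0$ are bounded in $H^t$ by $C\norm\zeta_{H^{t-1}}$. For an operator $Q$ we then have
\[
Q\zeta=Q\zeta_0+\sum_{i=1}^2\big(\p_iQ\zeta_i-(\ad_iQ)\zeta_i\big).
\]
So bounds for $Q$ and $\ad_iQ$ from $H^t$ to $H^{t+l}$ give a bound for $Q$ from $H^{t-1}$ to $H^{t+l-1}$. Four applications of this observation to the operators $\ad^\alpha G_1$ prove (2) for $t=-3/2$. The remaining values of $t$ follow by interpolation.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AB} F. Abergel, J.-H. Bailly. Stationary free surface viscous flows without surface tension in three dimensions. \emph{Differential Integral Equations} \textbf{25} (2012), 801--820.

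\bibitem{ABo} F. Abergel, J. L. Bona. A mathematical theory for viscous, free-surface flows over a perturbed plane. \emph{Arch. Rational Mech. Anal.} \textbf{118} (1992), 71--93.

\bibitem{AW} D. Abraham, M. H. Wheeler. Global bifurcation for steady viscous roll waves on an incline. Preprint (2026), arXiv:2607.21142.

\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg. Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II. \emph{Comm. Pure Appl. Math.} \textbf{17} (1964), 35--92.

\bibitem{BN} S. A. Banihashemi, H. Q. Nguyen. On large periodic traveling wave solutions to the free boundary Stokes and Navier--Stokes equations. Preprint (2026), arXiv:2601.14085.

\bibitem{Beale} J. T. Beale. The initial value problem for the Navier--Stokes equations with a free surface. \emph{Comm. Pure Appl. Math.} \textbf{34} (1981), 359--392.

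\bibitem{Bem} J. Bemelmans. On a free boundary problem for the stationary Navier--Stokes equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{4} (1987), 517--547.

\bibitem{CMT} G. Ciampa, R. Montalto, S. Terracina. Large amplitude traveling waves for the non-resistive MHD system. arXiv:2401.17943 (2024).

\bibitem{EM} D. G. Ebin, J. Marsden. Groups of diffeomorphisms and the motion of an incompressible fluid. \emph{Ann. of Math.} \textbf{92} (1970), 102--163.

\bibitem{Gir} E. Giroux. Convexit\'e en topologie de contact. \emph{Comment. Math. Helv.} \textbf{66} (1991), 637--677.

\bibitem{Ham} R. S. Hamilton. The inverse function theorem of Nash and Moser. \emph{Bull. Amer. Math. Soc.} \textbf{7} (1982), 65--222.

\bibitem{IP1} G. Iooss, P. I. Plotnikov. Small divisor problem in the theory of three-dimensional water gravity waves. \emph{Mem. Amer. Math. Soc.} \textbf{200} (2009), no. 940.

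\bibitem{IP2} G. Iooss, P. I. Plotnikov. Asymmetrical three-dimensional travelling gravity waves. \emph{Arch. Ration. Mech. Anal.} \textbf{200} (2011), 789--880.

\bibitem{Kato} T. Kato. \emph{Perturbation theory for linear operators.} Second edition. Springer, Berlin, 1976.

\bibitem{KT} J. Koganemaru, I. Tice. Traveling wave solutions to the inclined or periodic free boundary incompressible Navier--Stokes equations. \emph{J. Funct. Anal.} \textbf{285} (2023), Paper No. 110057.

\bibitem{LT} G. Leoni, I. Tice. Traveling wave solutions to the free boundary incompressible Navier--Stokes equations. \emph{Comm. Pure Appl. Math.} \textbf{76} (2023), 2474--2576.

\bibitem{Moser} J. Moser. A rapidly convergent iteration method and non-linear differential equations II. \emph{Ann. Scuola Norm. Sup. Pisa} \textbf{20} (1966), 499--535.

\bibitem{NT} H. Q. Nguyen, I. Tice. Traveling wave solutions to the one-phase Muskat problem: existence and stability. \emph{Arch. Ration. Mech. Anal.} \textbf{248} (2024), Paper No. 5.

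\bibitem{Oxt} J. C. Oxtoby. \emph{Measure and category.} Second edition. Springer, New York, 1980.

\bibitem{PdM} J. Palis, W. de Melo. \emph{Geometric theory of dynamical systems.} Springer, New York, 1982.

\bibitem{Peix} M. M. Peixoto. Structural stability on two-dimensional manifolds. \emph{Topology} \textbf{1} (1962), 101--120.

\bibitem{ST} N. Stevenson, I. Tice. Well-posedness of the stationary and slowly traveling wave problems for the free boundary incompressible Navier--Stokes equations. \emph{J. Funct. Anal.} \textbf{287} (2024), Paper No. 110617.

\bibitem{Zeh} E. Zehnder. Generalized implicit function theorems with applications to some small divisor problems I. \emph{Comm. Pure Appl. Math.} \textbf{28} (1975), 91--140.

\end{thebibliography}

\end{document}
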